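\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\symdiff}{\mathbin{\triangle}}
\numberwithin{equation}{section}

\title{A Deterministic $12^k$-Competitive Algorithm for the\\
Online $k$-Taxi Problem in General Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online $k$-taxi problem, $k$ taxis serve passengers in a metric
space. Each passenger names a pickup point and a destination and must be
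given a taxi at once. The cost is the distance that the taxis travel
without a passenger. Coester and Koutsoupias proved that no deterministic
algorithm is better than $(2^k-1)$-competitive. In general metric spaces,
however, a competitive ratio that depends only on $k$ was, to our
knowledge, available only for $k\le3$.

We prove that the generalized work function algorithm, with a suitable
parameter, is $12^k$-competitive for every $k$ and every metric space.
Hence, the optimal deterministic competitive ratio is $2^{\Theta(k)}$. The
analysis resembles an argument of Kuo for matching with delays, which charges
the waiting time of a request along an alternating path to an optimal
matching. We give each request a virtual waiting time, and instead of a
single optimal matching we use a binary tree of offline solutions that is built
backward in time.

We also extend the result to online metric matching in which servers and
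requests arrive in an arbitrary order. There, the ratio is $12^k$, where
$k$ is the largest number of simultaneously free servers, and the algorithm
does not need to know $k$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Consider a company that operates $k$ taxis. When a passenger calls, the
company sends one taxi to the pickup point, and this taxi becomes available
again at the destination of the passenger. The trip with the passenger has
the same length whichever taxi is sent. Thus, the only distance that the
company controls is the distance driven empty.

Minimizing this distance online is the \emph{$k$-taxi problem}. The problem
goes back to Fiat, Rabani, and Ravid~\cite{FRR}. The version above is also
called the \emph{hard} $k$-taxi problem, because the version that counts
the occupied trips as well is equivalent to the $k$-server
problem~\cite{CK}. We call an online algorithm \emph{$c$-competitive} if
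its cost never exceeds $c$ times the optimal offline cost. We do not use an
additive constant.

If every destination equals its pickup point, we obtain the $k$-server
problem, for which the work function algorithm has competitive ratio at
most $2k-1$~\cite{KP}. The $k$-taxi problem is provably harder. Coester and
Koutsoupias showed that no deterministic algorithm has a ratio below
$2^k-1$, even on Hierarchically Separated Trees (HSTs)~\cite{CK}. This
bound is attained on HSTs by a randomized algorithm~\cite{CK} and by the
deterministic Double Coverage algorithm~\cite{BCN}.

For a general metric space with $n$ points and aspect ratio $\Delta$,
several randomized algorithms are known. Their ratios include
$O(2^k\log n)$~\cite{CK}, $O((n\log k)^2\log n)$~\cite{BBCS}, and
$O(\log^3\Delta\,\log^2(nk\Delta))$~\cite{GKP}. They use embeddings into
HSTs, and each of these bounds grows with the metric space.

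In contrast, ratios that are independent of the metric space were obtained
only for few taxis. Coester and Koutsoupias gave a $9$-competitive
algorithm for $k=2$ and an $O(1)$-competitive algorithm for $k=3$ on a
line~\cite{CK}. Coester and Poon then gave an $O(1)$-competitive algorithm
for $k=3$ in general metric spaces~\cite{CP}. Whether a finite ratio is
possible for every $k$ is the main question raised by this line of work. To
our knowledge, it was open for every $k\ge4$, even for randomized
algorithms.

\subsection{Our Contribution and Techniques}
\label{sec:contribution}

We answer this question affirmatively. Let $\ALG$ and $\OPT$ denote the
online cost and the optimal offline cost, respectively.

\begin{theorem}
\label{thm:main}
For every $k\ge1$, the algorithm of Section~\ref{sec:algorithm} with
parameter $\lambda=6^{-k}$ is a deterministic online algorithm for the
$k$-taxi problem in any metric space, and on every input it satisfies
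\[
  \ALG\le12^k\cdot\OPT.
\]
The algorithm runs in polynomial time and uses only the distances between
points that have already appeared.
\end{theorem}

Together with the lower bound of~\cite{CK}, Theorem~\ref{thm:main} shows
that the optimal deterministic ratio is $2^{\Theta(k)}$. It does not
determine the base of the exponent, which lies between $2$ and $12$.

\paragraph{Charging along alternating paths.}
Our argument resembles Kuo's analysis of the Virtual Robust Matching (VRM)
algorithm for bipartite matching with delays~\cite{Kuo26}. In VRM, a
request waits until its waiting time pays for the net cost of an augmenting
path. Kuo first bounds the total cost by the total waiting time. He then
compares the offline matching of the algorithm with an optimal matching.
Their symmetric difference contains a path that starts at the waiting
request. If this path ends at a free server, then the algorithm could have
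used it, so its net cost is at least what the waiting time pays for. The
waiting time is charged to the optimal edges of this path.

In~\cite{Kuo26}, elapsed time counts as distance, so an old edge is charged
at a decaying rate. The $k$-taxi problem has no such decay. An idle taxi
costs nothing, and one old edge may lie on the paths of arbitrarily many
requests. We therefore need another way to keep an edge from being charged
too often.

\paragraph{The algorithm.}
We view a pickup as a request and a drop-off as the arrival of a new
server. The net cost of serving a request by a given taxi is the resulting
change in the value of an offline matching, plus $\lambda$ times the
distance driven. A request waits on a virtual clock until the clock reaches
the smallest net cost. The resulting rule is the generalized work function
algorithm~\cite{Burley,Sitters}. Thus, our contribution is the analysis and
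not the algorithm.

\paragraph{The analysis.}
Let $W$ be the total virtual waiting time. As
in~\cite{Kuo26}, we first show $\ALG\le W/\lambda$ and then show
$W\le2^k\OPT$.

For the second step, we collect each charge as soon as we make it. Given an
offline solution, we switch it along the alternating path of the request.
This moves one of its taxis by some distance $L$, and it lowers the cost of
the solution by at least the waiting time minus $\lambda L$. We keep both
the old and the new solution, each with half of the weight. Starting from
an optimal solution and going backward in time, we obtain a binary tree of
solutions. There are two cases, according to the event that we undo.
\begin{enumerate}
\item At a request, we split one leaf as above and record a debt
proportional to $\lambda L$. We choose the leaf by walking down the tree,
always to the side whose distinguishing taxi is far from the request. This
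rule forces the nodes on a root-to-leaf path to account for different
taxis. Hence, the height is at most $k$, and every leaf has weight at least
$2^{-k}$.
\item At a drop-off, every solution gives up one taxi. If they give up
taxis at different points, then the recorded differences between the
solutions become inaccurate, but the solutions also become cheaper. Once a
node is too inaccurate, these savings have paid its debt, and we remove it.
\end{enumerate}
A trip with a passenger changes all solutions in the same way, so its
length never enters the analysis.

\paragraph{Extension to arbitrary arrival orders.}
The proof does not use that pickups and drop-offs alternate. In
Section~\ref{sec:extension}, we consider online metric matching in which
servers and requests arrive in any order, and we remove the assumption that
$k$ is known.

\subsection{Other Related Work}
\label{sec:related}

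\paragraph{Work functions and layered graphs.}
The $k$-taxi problem generalizes the traversal of layered graphs of bounded
width~\cite{CK}. Burley proved that the generalized work function algorithm
is $O(k2^k)$-competitive for width $k$~\cite{Burley}, and Sitters proved
that it is competitive for the generalized $2$-server
problem~\cite{Sitters}. Trees whose leaves fork and disappear are a
standard tool for layered graphs~\cite{BCR}. Our exchange lemma is a form
of the quasiconvexity of Koutsoupias and Papadimitriou~\cite{KP}.
Buchbinder, Coester, and Naor analyzed Double Coverage for the $k$-taxi
problem on trees by constructing a dual solution backward in
time~\cite{BCN}. We also reverse time, but we construct primal solutions.

\paragraph{Online metric matching.}
If all $k$ servers are present from the start, the optimal deterministic
ratio is $2k-1$~\cite{KalP,KMV}. Net costs with a bias against new edges
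were used for this problem in Raghvendra's Robust Matching
algorithm~\cite{Rag}, on which VRM is based. When items may wait at a
linear cost, deterministic $O(\log m)$-competitive algorithms for $m$ pairs
are known in the bipartite case~\cite{Kuo26} and in the non-bipartite
case~\cite{Kuo26,ACKPZ}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Problem Definition}
\label{sec:definition}

Let $(X,d)$ be a metric space. In the $k$-taxi problem, the $k$ taxis start
at given points of $X$, and passengers $(s,e)\in X\times X$ arrive one at a
time. To serve $(s,e)$, a taxi must move to $s$, after which it is carried
to $e$ for free. The cost is the total length of all other movements.

It is convenient to work with the following problem, which we call
\emph{matching with server arrivals}. The input is a sequence of events
$t=1,\dots,T$. Each event is the arrival of a server or of a request at a
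point of $X$. A request must be matched immediately and irrevocably to a
\emph{free} server, that is, to a server that has arrived and is unmatched.
The cost of a match is the distance between the two points. We assume that
a free server exists whenever a request arrives. The offline optimum must
also match every request to a distinct server that arrived before it.

Let $n_t$ be the number of free servers after event $t$, with $n_0=0$. This
number does not depend on the algorithm. The \emph{width} of the input is
$\max_tn_t$.

\begin{lemma}
\label{lem:reduction}
A $c$-competitive algorithm for matching with server arrivals on inputs of
width $k$ yields a $c$-competitive algorithm for the $k$-taxi problem.
\end{lemma}
\begin{proof}
Start with one server arrival at each initial taxi position. Replace each
passenger $(s,e)$ by a request at $s$, followed by a server at $e$. The
width is $k$, and before each passenger the free servers are located at the
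taxis. We send the taxi that the matching algorithm selects, at the same
cost.

Conversely, take any offline taxi schedule. Match each pickup to the
previous drop-off of the same taxi, or to its initial position if there is
none. By the triangle inequality, this matching costs no more than the
schedule.
\end{proof}

From now on, we consider matching with server arrivals, and $\OPT$ refers
to this problem. Until Section~\ref{sec:extension}, the width is at most
$k$.

\subsection{Configurations and Their Distances}

A \emph{configuration} is a finite multiset of points. A \emph{signed
configuration} is a finitely supported function $\xi\colon X\to\mathbb Z$,
and its \emph{size} is $\sum_x\xi(x)$. We identify a configuration with its
multiplicity function. Thus, $B-x+y$ is obtained from $B$ by replacing one
copy of $x$ by $y$.

For a signed configuration $\xi$ of size zero, let
\[
  \|\xi\|=\max\Bigl\{\sum_xf(x)\xi(x):
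     f\colon X\to\mathbb R\text{ is $1$-Lipschitz}\Bigr\}.
\]
This quantity satisfies the triangle inequality, and $\|x-y\|=d(x,y)$. By
Kantorovich--Rubinstein duality, if $P$ and $Q$ are configurations of equal
size, then $\|P-Q\|$ is the minimum cost of a perfect matching between $P$
and $Q$.

\subsection{Offline Matchings and Alternating Paths}

Let $C$ be a configuration of size $n_t$. We define a bipartite graph
$G_t(C)$. One side consists of the servers of the first $t$ events. The
other side consists of the requests of these events and of one
\emph{terminal} for each element of $C$. A request is adjacent to the
servers that arrived before it, and a terminal is adjacent to all servers.
The cost of an edge is the distance between its endpoints.

The graph $G_t(C)$ has a perfect matching, because every request finds a
free server. The \emph{work function} $w_t(C)$ is the minimum cost of such
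a matching. In particular, $w_t(C)\ge0$ and $w_0(\emptyset)=0$.

\begin{lemma}
\label{lem:work}
Let $C$ be a configuration of size $n_t$.
\begin{enumerate}
\item[(a)] If event $t$ is a request at $s$, then $w_t(C)=w_{t-1}(C+s)$.
\item[(b)] If event $t$ is a server at $e$, then
$w_t(C)=\min_{x\in C}\bigl(w_{t-1}(C-x)+d(x,e)\bigr)$.
\end{enumerate}
Moreover, some configuration $B^*$ satisfies $w_T(B^*)\le\OPT$.
\end{lemma}
\begin{proof}
In (a), the last request is adjacent to all servers, so it behaves as a
terminal at $s$. In (b), the last server is adjacent only to terminals, and
we minimize over its partner. Finally, let $B^*$ consist of the locations
of the servers that an optimal solution leaves free. Match each of these
servers to its own terminal at cost zero.
\end{proof}

\begin{lemma}
\label{lem:exchange}
Let $A$ and $B$ be configurations of size $n_t$, and let $s\in B$. There is
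an element $a\in A$ such that
\[
  w_t(A-a+s)+w_t(B-s+a)\le w_t(A)+w_t(B).
\]
\end{lemma}
\begin{proof}
Let $M_A$ and $M_B$ be minimum-cost perfect matchings of $G_t(A)$ and
$G_t(B)$. We regard the terminals of $A$ and those of $B$ as different
vertices. In $M_A\symdiff M_B$, every terminal has degree one, and every
other vertex has degree zero or two. Hence, the terminal $s$ of $B$ is an
endpoint of an alternating path $P$ whose other endpoint is a terminal.

Starting from $s$, the path enters servers along edges of $M_B$ and leaves
them along edges of $M_A$. Thus, it ends at a terminal $a$ of $A$. The sets
$M_A\symdiff P$ and $M_B\symdiff P$ are perfect matchings of $G_t(A-a+s)$
and $G_t(B-s+a)$, respectively. Together, they use the same edges as $M_A$
and $M_B$, with the same multiplicities.
\end{proof}

\section{The Algorithm}
\label{sec:algorithm}

Fix $\lambda=6^{-k}$. Let $A_t$ be the configuration of the free servers of
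the algorithm after event $t$, with $A_0=\emptyset$.

\subsection{Net Costs and the Readiness Rule}

Suppose that event $t$ is a request at $s$. The \emph{net cost} of a free
server $a\in A_{t-1}$ is
\begin{equation}
  \varphi_t(a)=w_{t-1}(A_{t-1}-a+s)-w_{t-1}(A_{t-1})+\lambda\,d(a,s).
  \label{eq:net}
\end{equation}
The request has a virtual clock that starts at zero, and it is \emph{ready}
when the clock is at least the net cost of some free server. Its
\emph{waiting time} is therefore
\begin{equation}
  \tau_t=\max\Bigl\{0,\ \min_{a\in A_{t-1}}\varphi_t(a)\Bigr\}.
  \label{eq:wait}
\end{equation}
The clock is only a device for the analysis, and no event occurs while it
runs.

\subsection{Algorithm Description}

The algorithm handles two types of events.
\begin{enumerate}
\item \textbf{A server arrives at $e$.} Set $A_t=A_{t-1}+e$.
\item \textbf{A request arrives at $s$.} Choose $a_t\in A_{t-1}$ that
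minimizes $\varphi_t(a_t)$, breaking ties by any fixed rule. Match the
request to a free server at $a_t$, and set $A_t=A_{t-1}-a_t$.
\end{enumerate}
A request requires at most $k+1$ minimum-cost perfect matching computations
on the points seen so far.

\subsection{Basic Properties}

The next lemma corresponds to the observation in~\cite{Kuo26} that, while a
request waits, the net cost of its alternating path is large. Here, we use
it to make an offline solution cheaper.

\begin{lemma}
\label{lem:charge}
Suppose that event $t$ is a request at $s$ with $\tau_t>0$. For every
configuration $B$ of size $n_{t-1}$ with $s\in B$, there is a point
$a\ne s$ such that
\begin{equation}
  w_{t-1}(B-s+a)\le w_{t-1}(B)-\tau_t+\lambda\,d(a,s).
  \label{eq:charge}
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:exchange} to $A_{t-1}$, $B$, and $s$, and let
$a\in A_{t-1}$ be the resulting element. Because $\tau_t>0$, we have
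$\varphi_t(a)\ge\tau_t$. Hence,
\[
  w_{t-1}(B)-w_{t-1}(B-s+a)
  \ge w_{t-1}(A_{t-1}-a+s)-w_{t-1}(A_{t-1})
  \ge\tau_t-\lambda\,d(a,s).
\]
If $a=s$, this inequality would give $\tau_t\le0$.
\end{proof}

\section{Analysis}
\label{sec:analysis}

Let $W$ be the sum of $\tau_t$ over all requests. Section~\ref{sec:ledger}
bounds $\ALG$ in terms of $W$. Sections~\ref{sec:trees}--\ref{sec:server}
charge $W$ to offline solutions, and Section~\ref{sec:proof} combines the
two steps.

\subsection{Bounding the Total Cost by the Total Waiting Time}
\label{sec:ledger}

\begin{lemma}
\label{lem:ledger}
The algorithm satisfies $\lambda\cdot\ALG\le W$.
\end{lemma}
\begin{proof}
If event $t$ is a request at $s$, then Lemma~\ref{lem:work}(a) gives
$w_t(A_t)=w_{t-1}(A_{t-1}-a_t+s)$. By Eqs.~\eqref{eq:net}
and~\eqref{eq:wait},
\begin{equation}
  \lambda\,d(a_t,s)\le\tau_t+w_{t-1}(A_{t-1})-w_t(A_t).
  \label{eq:ledger}
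\end{equation}
If event $t$ is a server at $e$, then Lemma~\ref{lem:work}(b) with $x=e$
gives $0\le w_{t-1}(A_{t-1})-w_t(A_t)$. Summing over all events, we obtain
$\lambda\cdot\ALG\le W-w_T(A_T)\le W$.
\end{proof}

\subsection{Comparison Trees and the Charging Scheme}
\label{sec:trees}

We consider finite rooted trees in which every internal node $v$ has a left
child $v^0$ and a right child $v^1$. The depth of $v$ is $h(v)$, and the
root has depth zero. The \emph{height} of a tree is the largest depth of a
leaf.

\begin{definition}
\label{def:tree}
A \emph{comparison tree of size $n$} is such a tree with the following
data.
\begin{itemize}
\item Every node $v$ has a \emph{label} $B_v$, which is a signed
configuration of size $n$. The label of every leaf is a configuration.
\item Every internal node $v$ has a \emph{left point} $s_v$ and a
\emph{right point} $a_v$, with $L_v=d(s_v,a_v)>0$.
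\end{itemize}
\end{definition}

Ideally, the left child of $v$ has the same label as $v$, and the right
child differs from it by moving one element from $s_v$ to $a_v$. We measure
the deviation from this ideal by the \emph{errors} of the two edges below
$v$:
\[
  \err(v,v^0)=\|B_{v^0}-B_v\|,\qquad
  \err(v,v^1)=\|B_{v^1}-B_v-a_v+s_v\|.
\]
Let $E_v$ be the total error of all edges in the subtree rooted at $v$.

\begin{definition}
\label{def:valid}
A comparison tree is \emph{separated} if, for all internal nodes $u$ and
$v$,
\[
  d(s_u,s_v)\ge\frac{L_v}2\ \text{ if $u$ is in the subtree of $v^0$},
  \qquad
  d(s_u,a_v)\ge\frac{L_v}2\ \text{ if $u$ is in the subtree of $v^1$}.
\]
It is \emph{accurate} if $E_v<L_v/4$ for every internal node $v$. It is
\emph{valid} if it is separated and accurate.
\end{definition}

\paragraph{The charging scheme.}
The \emph{value} at time $t$ of a comparison tree $\T$ of size $n_t$ is
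\begin{equation}
  \Psi_t(\T)=\sum_{\ell\text{ leaf}}2^{-h(\ell)}\,w_t(B_\ell)
   +\lambda\sum_{v\text{ internal}}
     \Bigl(2\cdot3^{h(v)}E_v-2^{-h(v)-1}L_v\Bigr).
  \label{eq:value}
\end{equation}
The first sum is a weighted average of the costs of offline solutions. In
the second sum, the negative part is the debt of a node, and the positive
part holds the savings set aside for it.

We construct valid trees $\T_T,\T_{T-1},\dots,\T_0$, in this order, where
$\T_t$ has size $n_t$. Undoing a request $t$ will lower the value by at
least $2^{-k}\tau_t$, and undoing a server arrival will not raise it. Both
cases rely on the following bound on the height.

\subsection{The Height of a Valid Tree}
\label{sec:height}

\begin{lemma}
\label{lem:height}
A valid comparison tree of size $n$ has height at most $n$.
\end{lemma}
\begin{proof}
For a node $v$, let $C_v$ be the label of the leftmost leaf in the subtree
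of $v$. Thus, $C_v$ is a configuration, and $C_{v^0}=C_v$ if $v$ is
internal. For an internal node $v$, let $Q_v$ be the tree path between the
leftmost leaf of $v$ and the leftmost leaf of $v^1$, and let $\eta_v$ be
the total error of its edges. The only right edge of $Q_v$ is $(v,v^1)$.
Hence, the triangle inequality and accuracy give
\begin{equation}
  \|(C_{v^1}+s_v)-(C_v+a_v)\|\le\eta_v\le E_v<L_v.
  \label{eq:eta}
\end{equation}

Fix a root-to-leaf path $v_0,v_1,\dots,v_h$. For $j<h$, let $p_j=s_{v_j}$
if the path goes left at $v_j$, and let $p_j=a_{v_j}$ otherwise. For
$j<i\le h$, define
\[
  J(j,i)=\{j\}\cup\{l:j<l<i\text{ and the path goes right at }v_l\}.
\]
We prove the lemma in two steps.

\emph{Step 1: the errors along the path are small.} We claim that, for
$j<i<h$,
\begin{equation}
  \sum_{l\in J(j,i)\cup\{i\}}\eta_{v_l}\le2E_{v_j}<\frac{L_{v_j}}2.
  \label{eq:chain}
\end{equation}
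Write $J(j,i)\cup\{i\}=\{j<l_1<\dots<l_r\}$, so that $l_r=i$. Let $x_q$ be
the leftmost leaf of $v_{l_q}$ for $1\le q\le r$, and let $x_{r+1}$ be the
leftmost leaf of $v_i^1$. For $q<r$, our path goes right at $v_{l_q}$ and
then left until it reaches $v_{l_{q+1}}$. Hence, the leaves
$x_1,\dots,x_{r+1}$ are distinct, and $Q_{v_{l_q}}$ joins $x_q$ to
$x_{q+1}$ for every $q\le r$.

The leaf $x_1$ is the leftmost leaf of $v_{j+1}$. Thus, $Q_{v_j}$ joins
$x_1$ to the leftmost leaf $x_0$ of the other child of $v_j$, and $x_0$
differs from $x_1,\dots,x_{r+1}$.

The paths in Eq.~\eqref{eq:chain} therefore join consecutive members of a
sequence of distinct leaves, and all of them lie in the subtree of $v_j$. A
right edge lies on at most one of them. A left edge can lie on $Q_u$ only
if following left edges downward from it leads to an endpoint of $Q_u$, so
it lies on at most two of them. This proves the first inequality in
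Eq.~\eqref{eq:chain}, and accuracy gives the second.

\emph{Step 2: every node of the path accounts for a different element.} We
show by induction on $i\le h$ that the multiset $C_{v_i}$ has $i$ different
elements $y_0,\dots,y_{i-1}$ with
\begin{equation}
  d(y_j,p_j)\le\sum_{l\in J(j,i)}\eta_{v_l}\qquad\text{for all }j<i.
  \label{eq:induction}
\end{equation}
Here, two copies of the same point count as different elements. The
statement is trivial for $i=0$. Suppose that it holds for some $i<h$, and
write $v=v_i$.

By Eq.~\eqref{eq:eta}, there is a perfect matching of cost at most $\eta_v$
between $C_v+a_v$ and $C_{v^1}+s_v$. Because $\eta_v<L_v$, the added copy
of $s_v$ is not matched to the added copy of $a_v$. Hence, it is matched to
an element $z$ of $C_v$, and $d(z,s_v)\le\eta_v$.

The element $z$ is none of $y_0,\dots,y_{i-1}$. Indeed, if $z=y_j$, then
Eqs.~\eqref{eq:induction} and~\eqref{eq:chain} give
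$d(s_v,p_j)<L_{v_j}/2$, which contradicts separation. We now distinguish
the two directions.
\begin{enumerate}
\item If the path goes left at $v$, then $C_{v_{i+1}}=C_v$ and $p_i=s_v$.
We keep $y_0,\dots,y_{i-1}$ and set $y_i=z$.
\item If the path goes right at $v$, then $C_{v_{i+1}}=C_{v^1}$ and
$p_i=a_v$. The elements $y_0,\dots,y_{i-1}$ and the added copy of $a_v$ all
differ from $z$. Hence, they are matched to $i+1$ different elements of
$C_{v^1}$, each at distance at most $\eta_v$ from its partner. We take
these as the new $y_0,\dots,y_i$. In this case, $J(j,i+1)=J(j,i)\cup\{i\}$
for all $j<i$.
\end{enumerate}
In both cases, Eq.~\eqref{eq:induction} holds for $i+1$. For $i=h$, we
conclude that a configuration of size $n$ has $h$ different elements, so
$h\le n$.
\end{proof}

\subsection{Case 1: The Event Is a Request}
\label{sec:request}

\begin{lemma}
\label{lem:request}
Suppose that event $t$ is a request, and let $\T$ be a valid tree of size
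$n_t$. There is a valid tree $\T'$ of size $n_{t-1}$ with
$\Psi_{t-1}(\T')\le\Psi_t(\T)-2^{-k}\tau_t$.
\end{lemma}
\begin{proof}
Let $s$ be the location of the request. We add $s$ to the label of every
node. This changes no error, so the tree remains valid. By
Lemma~\ref{lem:work}(a), its value at time $t-1$ equals $\Psi_t(\T)$. If
$\tau_t=0$, we are done.

Otherwise, we walk down from the root. At an internal node $v$, we go left
if $d(s,s_v)\ge L_v/2$, and we go right otherwise. In the latter case, the
triangle inequality gives $d(s,a_v)\ge L_v/2$. Let $\ell$ be the leaf that
we reach, let $B$ be its label, and let $h$ be its depth. Applying
Lemma~\ref{lem:height} to $\T$, we have $h\le n_t=n_{t-1}-1\le k-1$.

Because $s\in B$, Lemma~\ref{lem:charge} provides a point $a\ne s$ that
satisfies Eq.~\eqref{eq:charge}. We turn $\ell$ into an internal node with
label $B$, left point $s$, and right point $a$. Its left child is a leaf
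with label $B$, and its right child is a leaf with label $B-s+a$. Let $\T'$
be the resulting tree.

The two new edges have error zero. Thus, $E_\ell=0$, no other $E_v$
changes, and $\T'$ is accurate. It is separated by the choice of $\ell$.
Finally, the split changes the value by
\[
  2^{-h-1}\bigl(w_{t-1}(B-s+a)-w_{t-1}(B)\bigr)-2^{-h-1}\lambda\,d(s,a)
  \le-2^{-h-1}\tau_t\le-2^{-k}\tau_t.\qedhere
\]
\end{proof}

\subsection{Case 2: The Event Is a Server Arrival}
\label{sec:server}

Undoing a server arrival creates errors. We first show that the leaves pay
for these errors, and we then show how to restore accuracy.

\begin{lemma}
\label{lem:server}
Suppose that event $t$ is a server arrival, and let $\T$ be a valid tree of
size $n_t$. There is a separated tree $\T'$ of size $n_{t-1}$ with
$\Psi_{t-1}(\T')\le\Psi_t(\T)$.
\end{lemma}
\begin{proof}
Let $e$ be the location of the server. By Lemma~\ref{lem:work}(b), every
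leaf $\ell$ has an element $x_\ell\in B_\ell$ with
\[
  w_{t-1}(B_\ell-x_\ell)=w_t(B_\ell)-\delta_\ell,
  \qquad\text{where }\delta_\ell=d(x_\ell,e).
\]
We obtain $\T'$ by subtracting $x_\ell$ from the label of each leaf $\ell$
and subtracting $e$ from the label of each internal node. The shape of the
tree and the points $s_v$ and $a_v$ do not change, so $\T'$ is separated.

The error of an edge between two internal nodes does not change. The error
of the edge above a leaf $\ell$ grows by at most
$\|e-x_\ell\|=\delta_\ell$, and this edge is counted in $E_v$ exactly for
the $h(\ell)$ proper ancestors $v$ of $\ell$. Therefore,
\begin{equation}
  \Psi_{t-1}(\T')-\Psi_t(\T)
  \le\sum_\ell\delta_\ell
      \Bigl(-2^{-h(\ell)}+2\lambda\sum_{j=0}^{h(\ell)-1}3^j\Bigr)
  \le\sum_\ell\delta_\ell\bigl(-2^{-h(\ell)}+\lambda\,3^{h(\ell)}\bigr).
  \label{eq:server}
\end{equation}
By Lemma~\ref{lem:height}, we have $h(\ell)\le n_t\le k$. Thus,
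$\lambda\le6^{-h(\ell)}$, and no summand on the right is positive.
\end{proof}

\begin{lemma}
\label{lem:prune}
For every separated tree $\T$ of size $n_t$, there is a valid tree $\T'$ of
size $n_t$ with $\Psi_t(\T')\le\Psi_t(\T)$.
\end{lemma}
\begin{proof}
Suppose that some internal node $v$ has $L_v\le4E_v$, and let $h=h(v)$. For
$b\in\{0,1\}$, let $\T^b$ be the tree in which the subtree of $v$ is
replaced by the subtree of $v^b$. All remaining nodes keep their labels and
points. If two nodes remain and one is an ancestor of the other, then the
same was true in $\T$, on the same side. Hence, $\T^0$ and $\T^1$ are
separated. We show that
\begin{equation}
  \tfrac12\bigl(\Psi_t(\T^0)+\Psi_t(\T^1)\bigr)\le\Psi_t(\T).
  \label{eq:average}
\end{equation}
Three groups of terms in Eq.~\eqref{eq:value} are affected.
\begin{enumerate}
\item \emph{The proper descendants of $v$.} Let $S^b$ be the sum of the
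terms of the nodes in the subtree of $v^b$ in $\T$. In $\T^b$, these nodes
move up one level, and their quantities $E_u$ do not change. The terms of
the leaves and the negative parts double, and the nonnegative parts
$2\lambda\,3^{h(u)}E_u$ do not increase. Thus, these nodes contribute at
most $2S^b$ to $\Psi_t(\T^b)$. On average over $b$, the proper descendants
contribute at most $S^0+S^1$, which is their contribution to $\Psi_t(\T)$.
\item \emph{The proper ancestors of $v$.} If $v$ has a parent $u$, then
$\T^b$ has a new edge $(u,v^b)$. By the triangle inequality, its error is
at most $\err(u,v)+\err(v,v^b)+bL_v$. Hence, the total error below each
proper ancestor grows by at most $bL_v$. On average over $b$, the terms of
these ancestors grow by at most
\begin{equation}
  \frac{L_v}2\cdot2\lambda\sum_{j=0}^{h-1}3^j
  =\frac{\lambda(3^h-1)}2\,L_v\le2\lambda(3^h-1)E_v.
  \label{eq:ancestors}
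\end{equation}
\item \emph{The node $v$.} Its term disappears from both trees. This term
is
\begin{equation}
  \lambda\bigl(2\cdot3^hE_v-2^{-h-1}L_v\bigr)
  \ge\lambda\bigl(2\cdot3^hE_v-L_v/2\bigr)\ge2\lambda(3^h-1)E_v.
  \label{eq:node}
\end{equation}
\end{enumerate}
The decrease in the third group covers the increase in the second group,
which proves Eq.~\eqref{eq:average}. We replace $\T$ by the one of $\T^0$
and $\T^1$ with the smaller value. The number of nodes decreases, so after
finitely many such steps the tree is accurate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Let $\T_T$ be a single leaf whose label is the configuration $B^*$ of
Lemma~\ref{lem:work}. This tree is valid, and $\Psi_T(\T_T)\le\OPT$. For
$t=T,\dots,1$, we obtain a valid tree $\T_{t-1}$ from $\T_t$ as follows. If
event $t$ is a request, we apply Lemma~\ref{lem:request}. If it is a server
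arrival, we apply Lemma~\ref{lem:server} and then Lemma~\ref{lem:prune}.
Adding up the changes in value gives
\[
  \Psi_0(\T_0)\le\OPT-2^{-k}W.
\]

The tree $\T_0$ is valid and has size $n_0=0$. By Lemma~\ref{lem:height},
it is a single leaf, whose label is the empty configuration. Hence,
$\Psi_0(\T_0)=w_0(\emptyset)=0$, and $W\le2^k\OPT$. By
Lemma~\ref{lem:ledger},
\[
  \ALG\le\frac W\lambda\le6^k\cdot2^k\cdot\OPT=12^k\cdot\OPT
\]
on every input of width at most $k$. Lemma~\ref{lem:reduction} transfers
this bound to the $k$-taxi problem.\qed

\section{Extension to Matching with Server Arrivals of Unknown Width}
\label{sec:extension}

In the $k$-taxi problem, the width is known from the start. If servers and
requests arrive in an arbitrary order, then the width is revealed only over
time. We show that this does not affect the competitive ratio.

\begin{theorem}
\label{thm:extension}
There is a deterministic online algorithm for matching with server arrivals
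that knows neither the metric space nor the width in advance and satisfies
$\ALG\le12^k\cdot\OPT$ on every input of width $k$.
\end{theorem}

By Lemma~\ref{lem:reduction}, the lower bound $2^k-1$ of~\cite{CK} applies
to this problem as well. Thus, allowing servers to arrive late raises the
optimal deterministic ratio from $2k-1$ to $2^{\Theta(k)}$, and no further.

\subsection{The Algorithm}

Let $k_t=\max_{t'\le t}n_{t'}$ be the width seen up to event $t$, and let
$\lambda_t=6^{-k_t}$. We run the algorithm of Section~\ref{sec:algorithm},
except that we use $\lambda_t$ in place of $\lambda$ in Eq.~\eqref{eq:net}.
The sequence $\lambda_t$ is nonincreasing, and $\lambda_t\ge6^{-k}$ for all
$t$.

\subsection{Proof of Theorem~\ref{thm:extension}}

Eqs.~\eqref{eq:charge} and~\eqref{eq:ledger} hold with $\lambda_t$ in place
of $\lambda$, by the same proofs. Summing as in Lemma~\ref{lem:ledger}
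gives $6^{-k}\ALG\le W$. It remains to prove $W\le2^k\OPT$.

We construct the trees as before. An internal node $v$ that is created
while we undo event $t$ now stores the number $\lambda_v=\lambda_t$. In
Eq.~\eqref{eq:value}, we multiply the term of $v$ by $\lambda_v$ instead of
$\lambda$. Events are undone in decreasing order, and a node is always
created after its ancestors. Hence, two properties hold throughout.
\begin{enumerate}
\item[(i)] Every internal node $v$ of $\T_t$ satisfies
$\lambda_v\le\lambda_t$.
\item[(ii)] If an internal node $u$ is an ancestor of an internal node $v$,
then $\lambda_u\le\lambda_v$.
\end{enumerate}

Lemma~\ref{lem:height} does not involve the parameter. In
Lemma~\ref{lem:request}, the new node has $\lambda_\ell=\lambda_t$, which
is the coefficient in Eq.~\eqref{eq:charge}, so the calculation is
unchanged. In Lemma~\ref{lem:server}, property~(i) gives
Eq.~\eqref{eq:server} with $\lambda_t$ in place of $\lambda$. Its summands
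are again nonpositive, because $h(\ell)\le n_t\le k_t$. In
Lemma~\ref{lem:prune}, property~(ii) gives Eq.~\eqref{eq:ancestors} with
$\lambda_v$ in place of $\lambda$, and Eq.~\eqref{eq:node} holds with
$\lambda_v$ as well.

Thus, the argument of Section~\ref{sec:proof} yields $W\le2^k\OPT$, and
$\ALG\le6^kW\le12^k\cdot\OPT$.\qed

\section{Concluding Remarks}
\label{sec:conclusion}

Several parts of this paper come from earlier work. The algorithm is the
generalized work function algorithm, and Lemma~\ref{lem:exchange} is the
quasiconvexity of~\cite{KP}. The language of waiting times follows
\cite{Kuo26}, where the two-step plan, and the use of the
alternating path of a waiting request to certify its waiting time, have
counterparts. We do not use the harmonic bound on the charge rate
in~\cite{Kuo26}, which depends on the number of requests. The comparison
tree takes its place. The new ingredients are the rule that selects the
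leaf to split and the resulting bound on the height in
Lemma~\ref{lem:height}.

Two questions remain. The first is to close the gap between $2^k-1$ and
$12^k$. The second is whether a randomized algorithm can achieve a ratio
that is polynomial in $k$ in every metric space. Our bound on the height
allows a leaf to have weight $2^{-k}$, so the present analysis does not
address this question.

\section*{AI Usage and Methodology}

This paper, including its proofs, was written by an AI model (Claude,
Anthropic), using terminology from~\cite{Kuo26}. The proofs have not
been checked by a human referee or by a proof assistant. The account of
earlier work on the $k$-taxi problem is based on the model's recollection
of the cited papers, and it may miss recent preprints.

\end{document}
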